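\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\eps}{\varepsilon}

\title[The Planar Five-Body Problem]{Almost Sure Global Existence for the Planar Five-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for any five positive masses, Newton's equations in the plane have a global solution for Lebesgue-almost every initial condition. The proof uses a piecewise Lyapunov function whose interface fluxes are small on average. The problem is critical: the main flux gains no power of the speed, and it is controlled only because the time before a singularity is finite. We also show, for any number of bodies in any dimension, that the initial conditions leading to a non-collision singularity contain no open set.
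\end{abstract}

\maketitle

\section{Introduction}

We consider Newton's equations
\begin{equation}\label{newton}
\ddot q_i=\sum_{k\ne i}m_k\frac{q_k-q_i}{|q_k-q_i|^3},\qquad i=1,\dots,N,
\end{equation}
with masses $m_i>0$. Except where we say otherwise, $N=5$ and $q_i\in\R^2$.

A solution of \eqref{newton} can end in finite time in two ways. Either the positions converge and some bodies collide, or the size of the system tends to infinity. The second event is a \emph{non-collision singularity}. Examples were constructed by Xia \cite{Xia} for five bodies in space, by Gerver \cite{Ger91} for many bodies in the plane, and by Xue \cite{Xue} for four bodies in the plane. A planar five-body mechanism was proposed earlier in \cite{Ger84}. The first problem on Simon's 1984 list \cite{Simon} asks whether the singular initial conditions have measure zero.

Collisions have measure zero for every $N$ \cite{Saari71,FK}. For non-collision singularities, Saari \cite{Saari77} proved the corresponding statement for four bodies; see also Fleischer \cite{Fl} and Knauf \cite{Kn}. The most general result we know is that of Quaschner \cite{Qu}, which allows any $N$ but requires each diverging subsystem to have at most four bodies. Here we settle the planar five-body problem, with no condition on the masses or on the pattern of encounters. We also prove a weaker, topological statement for all $N$.

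The layout of our proof mirrors the work of Herzog and Mattingly \cite{HM} on noise-induced stabilization, which builds on \cite{AKM}. In their equations explosion is confined to thin channels. They divide the routes to infinity into regions by scaling, and build a Lyapunov function in each region from the dominant part of the generator. The channel is treated as an exit problem, and the pieces are joined by controlling a flux along the interfaces.

Our argument has analogous parts, with a random initial condition in place of the noise. The dominant dynamics are those of isolated clusters, the local Lyapunov functions are their binding energies, and the channel is the set where three bodies are close together and far from the other two. Our fluxes have no sign, so we bound their integrals over phase space. This use of Liouville's theorem is in the tradition of \cite{Saari77} and of the Poincar\'e surface method of Fleischer and Knauf \cite{FKw}. Taking a weighted maximum over clusters is a device of Graf \cite{Graf}.

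Section~\ref{s:heur} gives a scaling argument that explains why the plane is critical. Section~\ref{s:main} states the results, and Section~\ref{s:outline} reduces the first of them to two estimates. The Lyapunov function is built in Sections~\ref{s:first} and~\ref{s:exit}, and its fluxes are estimated in Section~\ref{s:proof}. Section~\ref{s:allN} treats general $N$. Two perturbation lemmas are proved in Appendix~\ref{s:app}.

\section{Heuristic Discussion of the Critical Scaling}\label{s:heur}

The argument in this section is not rigorous and is not used later.

Suppose the system has size $L$ and its parts move at speed $v$. The energy is supplied by a binary of size $v^{-2}$, whose internal states fill a volume $v^{-4}$ of a unit energy shell. The binary can release more energy only when a third body comes within a distance of order $v^{-2}$. The flux of such bodies is $v^2\cdot v\cdot v^{-2}=v$. The other two bodies fill a volume $(vL)^4$, which conservation of angular momentum reduces to $(vL)^3$. After the encounter some piece must be aimed at another, to within an angle $v^{-2}/L$. The orbits that get past speed $v$ should therefore have measure at most
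\begin{equation}\label{count}
v^{-4}\cdot v\cdot(vL)^3\cdot\frac{v^{-2}}{L}=\Big(\frac Lv\Big)^2 .
\end{equation}

In space the same count gives $v^{-6}L$, so powers of $v$ can be wasted. In the plane none can, since we know only that $L/v\to0$. Moreover, distant encounters deflect the flight, and allowing for them will cost a factor $\log^2v$.

The remedy is that $L/v$ is a lower bound for the time in which the system doubles in size. Along the speeds $v=2^n$ these times are summable, so $L/v=o(1/n)$ along a subsequence. This is just enough to absorb $\log^2v$.

\section{Main Results: Global Existence and the Size of the Singular Set}\label{s:main}

\begin{theorem}\label{t:main}
Let $N=5$, let $q_i\in\R^2$, and let the masses be positive. For Lebesgue-almost every initial condition, the solution of \eqref{newton} exists for all $t\in\R$.
\end{theorem}

\begin{remark}
Planar initial conditions form a null set in the spatial phase space. Hence Theorem~\ref{t:main} would not follow from its spatial analogue, which we do not treat.
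\end{remark}

With a sixth body the count \eqref{count} is multiplied by $(vL)^2$ and is no longer small. Symplectic rigidity still gives the following.

\begin{theorem}\label{t:allN}
For every $N$, every dimension at least two and all positive masses, the set of initial conditions leading to a non-collision singularity has empty interior.
\end{theorem}

\begin{remark}
Theorem~\ref{t:allN} does not say that global solutions are dense. It leaves open the possibility of an open set filled by the two kinds of singularity together.
\end{remark}

\section{Proving Theorem~\ref{t:main}: An Outline}\label{s:outline}

We fix the center of mass at the origin. Write $x=(q,\dot q)$, and let $T(x)$ be the forward time of existence. Put $r_{ik}=|q_i-q_k|$ and
\[
K=\tfrac12\sum m_i|\dot q_i|^2,\quad U=\sum_{i<k}\frac{m_im_k}{r_{ik}},\quad
J=\sum m_i\,q_i\times\dot q_i,\quad I=R^2=\sum m_i|q_i|^2 .
\]
The flow preserves $H=K-U$, the scalar $J$ and Lebesgue measure. Also $\ddot I=2U+4H$.

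We use three known facts, valid for all $N$ in dimension at least two.
\begin{enumerate}[(i)]
\item If $T<\infty$, then $U\to\infty$ as $t\uparrow T$ (Painlev\'e; see \cite[Section~2]{FK}).
\item If $T<\infty$ and $q(t)$ has no limit as $t\uparrow T$, then $I\to\infty$ (von Zeipel; see \cite{McG}).
\item The set where $T<\infty$ and $q(t)$ has a limit is null \cite{Saari71,FK}.
\end{enumerate}

For $A\ge1$, let $\cN$ be the Borel set of states such that
\[
|x|,|H|,|J|\le A,\qquad T\le1,\qquad \lim_{t\uparrow T}I=\infty,\qquad I\ge1,\ \dot I>0,\ \ddot I\ge0\ \text{ on }[0,T).
\]
It has finite measure. By (i) and (ii), every orbit with a non-collision singularity lies in $\cN$ at some rational time, for some integer $A$. By (iii) and time reversal, it suffices to show that $|\cN|=0$.

We write $a\lesssim b$ if $a/b$ is bounded above by a constant depending only on $A$ and the masses, and $a\asymp b$ if also $b\lesssim a$. Since $T\le 1$ on $\cN$, Liouville's theorem gives, for every measurable $g\ge0$,
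\begin{equation}\label{occ}
\int_{\cN}\int_0^{T(x)}g(x(t))\,dt\,dx\le\int_{\{|H|,|J|\le A,\ R\ge1\}}g\,dx .
\end{equation}

We will stop each orbit when its speeds first reach order $2^n$, and call $\eps_n$ its size at that time divided by $2^n$. The stopping rule involves a parameter $\alpha\in[1,2]$, which locates an interface.

\begin{theorem}\label{t:two}
There are measurable functions $\eps_n:\cN\times[1,2]\to(0,\infty)$, $n\ge n_0$, such that
\begin{enumerate}[(a)]
\item $\sum_n\eps_n\lesssim1$;
\item $|\{\eps_n\le\eps\}|\lesssim\eps^2n^2+\eps^{3/2}+n2^{-n/3}$ for every $\eps\in(0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By (a), $\sum_n\int\eps_n<\infty$, so $n\int\eps_n\to0$ along a subsequence. Fix $\eta\in(0,1)$. Markov's inequality and (b) with $\eps=\eta/n$ give
\[
|\cN|\lesssim\frac n\eta\int\eps_n+\eta^2+n^{-3/2}+n2^{-n/3}.
\]
Let $n\to\infty$ along the subsequence, and then let $\eta\to0$.
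\end{proof}

\section{Building the Lyapunov Function: First Steps}\label{s:first}

\subsection{Binding Energies}
For a set $C$ of bodies let $c_C$ be its center of mass. Let $K_C$ be its kinetic energy relative to $c_C$, and let $U_C$ be the part of $U$ coming from pairs in $C$. The internal energy $h_C=K_C-U_C$ is conserved when $C$ is isolated. Define
\[
\Psi=\max_{|C|\ge2}\,3^{2-|C|}(-h_C).
\]
A set attaining the maximum is \emph{active}. Along an orbit $\Psi$ is locally Lipschitz, and at almost every time $|\dot\Psi|\le|\dot h_C|$ for an active $C$.

Start from five singletons and repeatedly merge the two closest blocks, measuring the distance between blocks by their closest members. Let $r_1\le\dots\le r_4$ be the merging distances. Let $\zeta_k$ join the centers of mass of the two blocks in the $k$th merger. These are the \emph{adapted Jacobi coordinates}. They satisfy $|\zeta_k|\lesssim r_k$ and $r_4\asymp R$. Every pair other than the first is at distance at least $r_2$.

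\begin{lemma}\label{l:basic}
Let $|H|\le A$, $R\ge1$ and $v\ge1$.
\begin{enumerate}[(a)]
\item Suppose $\Psi\le v^2$. If the blocks of a partition are at least $r$ apart, their centers of mass have speed $\lesssim v+r^{-1/2}$. In particular $|\dot\zeta_k|\lesssim v+r_k^{-1/2}$ and $|\dot I|\lesssim vR$.
\item If $\Psi=v^2$, every active set has diameter $\lesssim v^{-2}$.
\item Suppose $h_{12}\le-v^2/2$. Let $\xi=q_1-q_2$, and let $\delta$ be the distance from this pair to the other bodies. Then
\[
|\xi|\lesssim v^{-2},\qquad|\xi||\dot\xi|\lesssim v^{-1},\qquad|\dot h_{12}|\lesssim v^{-1}\delta^{-3}.
\]
\item If $\Psi=v^2$, $r_2\lesssim v^{-2}$ and $C$ is active, then $|\dot h_C|\lesssim r_1^{-1/2}r_2^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The kinetic energy of the centers of mass is $H-\sum_Ch_C+O(1/r)$, the sum being over the blocks. Also $|\dot I|\lesssim\sum|\zeta_k||\dot\zeta_k|$.

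(b) Split an active set $C$ into nonempty parts $C'$ and $C''$. Then
\[
U_C-U_{C'}-U_{C''}\ge-h_C+h_{C'}+h_{C''}\ge3^{|C|-3}v^2 .
\]
So the two parts are within distance $O(v^{-2})$. This holds for every splitting, which gives the claim.

(c) We have $U_{12}\ge v^2/2$ and $|\dot\xi|^2\lesssim|\xi|^{-1}$. The accelerations of $q_1$ and $q_2$ due to the other bodies differ by $O(|\xi|\delta^{-3})$.

(d) Let $\delta$ be the distance from $C$ to its complement. Then $|\dot h_C|\lesssim K_C^{1/2}\delta^{-2}$ and $K_C\le U_C\lesssim1/r_1$. It remains to show $\delta\gtrsim r_2$.

If $\delta<r_2$, the closest pair consists of some $i\in C$ and $k\notin C$, and so $K_C\le U_C\lesssim1/r_2$. Pick $l\in C\setminus\{i\}$. By this bound and (a), the velocities $\dot q_i-\dot q_l$, $\dot q_l$ and $\dot c_{ik}$ are all $O(r_2^{-1/2})$. Hence $K_{ik}\lesssim1/r_2$, and $1/\delta\lesssim K_{ik}-h_{ik}\lesssim1/r_2+v^2\lesssim1/r_2$.
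\end{proof}

\subsection{Counting Volume}
In Jacobi coordinates, with reduced masses $\mu_k$, we have $J=\sum\mu_k\zeta_k\times\dot\zeta_k$. The velocity $\dot\zeta_1$ enters $H$ only through $\mu_1|\dot\zeta_1|^2/2$. We will integrate over sets where $|H|,|J|\le A$ and $|\zeta_1\times\dot\zeta_1|\lesssim1$. The last bound follows from Lemma~\ref{l:basic}(a),(b) whenever $\Psi\ge1$. For integrands that do not depend on $\dot\zeta_1$, we have three rules.
\begin{enumerate}[(V1)]
\item The variables $(\zeta_1,\dot\zeta_1)$ with $|\zeta_1|\lesssim\rho$ contribute $O(\rho^2)$. Indeed, $|H|\le A$ confines $\dot\zeta_1$ to an annulus or disc of area $O(1)$. The other variables remain subject to $|J'|\lesssim1$, where $J'=J-\mu_1\zeta_1\times\dot\zeta_1$.
\item A pair with $|\zeta_k|\lesssim\rho$ and $|\dot\zeta_k|\lesssim v+|\zeta_k|^{-1/2}$ contributes $O(\rho^2v^2+\rho)$.
\item The last pair, with $|\zeta_4|,|\dot\zeta_4|\lesssim\lambda$, contributes $O(\lambda^2)$. Indeed, $|J'|\lesssim1$ confines $\dot\zeta_4$ to a strip of width $O(1/|\zeta_4|)$.
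\end{enumerate}
We sum without comment over the finitely many labelings and coordinate systems.

\section{The Regions and the Exit Problem}\label{s:exit}

Fix a large $n$ and put $\lambda=2^n$. Three large constants $M_0,M_1,M$, depending only on $A$ and the masses, will be chosen in that order. Where $\Psi>0$ we write $v=\Psi^{1/2}$.

\subsection{The Channel}
For a triple $\tau$ let $s_\tau^2=\sum_{i\in\tau}m_i|q_i-c_\tau|^2$. The point $c_\tau$ and the two bodies outside $\tau$ form the \emph{outer triangle}. Let $d_\tau$ be the length of its shortest side, and set
\[
\vartheta_\tau=\frac{\lambda s_\tau^2+\lambda^{-2}}{d_\tau^3}+M_0\frac{s_\tau^2}{d_\tau^2},\qquad
\vartheta=\min\big(3,\min_\tau\vartheta_\tau\big).
\]
The \emph{channel} is the set $\{\vartheta<\alpha\}$. If $\vartheta_\tau\le3$, then
\begin{equation}\label{in}
s_\tau^2\le3d_\tau^2/M_0,\qquad s_\tau^2/d_\tau^3\le3/\lambda,\qquad d_\tau\gtrsim\lambda^{-2/3}.
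\end{equation}
For large $M_0$ at most one triple has $\vartheta_\tau\le3$. Indeed, any other triple $\tau'$ meets both $\tau$ and its complement, so $s_{\tau'}\gtrsim d_\tau\gg s_\tau$. We then drop the subscript and label $\tau=\{1,2,3\}$. In the other direction,
\begin{equation}\label{out}
\vartheta_\tau\ge1,\quad s_\tau\lesssim\rho\lesssim1\quad\Longrightarrow\quad
d_\tau,\ r_3\lesssim\ell(\rho):=(\lambda\rho^2+\lambda^{-2})^{1/3}.
\end{equation}

Inside the channel we do not follow the internal motion of the triple. Let $K_\ext$ and $U_\ext$ be the analogues of $K$ and $U$ for the outer triangle, with the mass of $\tau$ placed at $c_\tau$. The local Lyapunov function there is
\[
W=K_\ext-U_\ext-H .
\]
Expand the potential and the forces about $c_\tau$. The first-order terms vanish, so \eqref{in} gives
\begin{equation}\label{W}
|W+h_\tau|\lesssim\frac{s^2}{d^3}\lesssim\frac1\lambda,\qquad
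|\dot W|\lesssim K_\ext^{1/2}\frac{s^2}{d^4}\lesssim K_\ext^{1/2},\qquad
K_\ext=W+O(\lambda^{2/3}).
\end{equation}

\subsection{The Stopping Time}
For $(x,\alpha)\in\cN\times[1,2]$ define
\[
\sigma_n=\inf\{t<T:\ \vartheta\ge\alpha\text{ and }\Psi\ge\lambda^2\},
\]
with $\sigma_n=T$ if there is no such time. Since $U=K-H$ is bounded on $\cN$, we have $\vartheta=3$ and $\Psi\le\lambda^2/4$ at time zero for all $n\ge n_0$.

An \emph{excursion} is a maximal open time interval spent in the channel. The triple is constant along it. If an excursion starts before $\sigma_n$, then at its start $-h_\tau\le3\Psi\le3\lambda^2$. Its length is at most one, so \eqref{W} gives a constant $C_0$ such that
\begin{equation}\label{Kext}
K_\ext\le C_0\lambda^2\quad\text{and}\quad|\dot W|\lesssim\lambda\qquad\text{throughout the excursion.}
\end{equation}

\begin{lemma}\label{l:growth}
Let $t_*<T$ satisfy $t_*\le\sigma_n$ and $R(t_*)\ge2R(0)$. Define $t_0$ by $R(t_0)=R(t_*)/2$. Then $t_*-t_0\gtrsim R(t_*)/\lambda$.
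\end{lemma}

\begin{proof}
Let $t'$ be the supremum of the times in $[t_0,t_*)$ spent outside the channel, or $t'=t_0$ if there are none. On $(t',t_*)$ put $R_\ext=(R^2-s^2)^{1/2}$. Then $0.9R\le R_\ext\le R$ for large $M_0$, and $|\dot R_\ext|\lesssim\lambda$ by \eqref{Kext}. This proves the lemma if $R(t')\le0.8R(t_*)$.

Otherwise $t'>t_0$, so $\Psi(t')\le\lambda^2$. Convexity of $I$ and Lemma~\ref{l:basic}(a) give
\[
R(t_*)^2\lesssim I(t')-I(t_0)\le\dot I(t')(t'-t_0)\lesssim\lambda R(t_*)(t_*-t_0).\qedhere
\]
\end{proof}

Thus $R\lesssim\lambda$ before $\sigma_n$. Since $R\to\infty$, we have $\sigma_n<T$, and we define
\[
\eps_n=2^{-n}R(\sigma_n).
\]

\begin{proof}[Proof of Theorem~\ref{t:two}(a)]
The indices with $R(\sigma_n)<2R(0)$ contribute $O(1)$. Group the others by the integer $k$ for which $2^k\le R(\sigma_n)<2^{k+1}$. The sum over one group is at most four times its first term. By Lemma~\ref{l:growth}, that term is bounded by a constant times the time spent in $\{2^{k-1}\le R\le2^{k+1}\}$. These times add up to at most $2$.
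\end{proof}

\subsection{The Cost of an Excursion}
Fix $\eps\in(0,1]$ and put $L=\eps\lambda$. From now on we consider only orbits with $R(\sigma_n)\le L$, and only excursions $(t_-,t_+)\subset[0,\sigma_n]$. Every endpoint of such an excursion with $\Psi\ge\lambda^2/16$ lies in the \emph{layer}
\[
\cL=\{|H|,|J|\le A,\ \ 1\le R\le L,\ \ 1\le\vartheta\le2,\ \ K_\ext\le C_0\lambda^2,\ \ \Psi\ge\lambda^2/16\}.
\]
On $\cL$ the first two mergers take place inside $\tau$, and $r_2\asymp s$. Lemma~\ref{l:basic}(a) gives $|\dot s|\lesssim v+s^{-1/2}$. Also $|\dot d|\lesssim\lambda\lesssim v$. Hence
\begin{equation}\label{beta}
|\dot\vartheta|\lesssim\beta:=(v+s^{-1/2})/s .
\end{equation}

By Lemma~\ref{l:basic}(b) and \eqref{in}, every active set at a point of $\cL$ lies in $\tau$. Call the point \emph{tight} if $s\le M_1v^{-2}$, and \emph{split} otherwise. For large $M_1$, a split point has exactly one active set. It is a pair, which we label $\{1,2\}$. Put
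\[
Y=q_3-c_{12},\qquad V=\dot Y,\qquad D=|Y|,\qquad u=|V|,\qquad j=|Y\times V| .
\]
Then $|\xi|\ll D\asymp s$, $u\lesssim v$ and $\beta\lesssim v/D$. By \eqref{W}, with $\mu$ the reduced mass of $Y$,
\begin{equation}\label{jump}
\Psi-W=\tfrac12\mu u^2-P+O(1/\lambda),\qquad 0<P:=U_\tau-U_{12}\lesssim1/D .
\end{equation}
Let $b$ be the distance from the origin to the ray $\{Y-tV:t\ge0\}$. So $b=j/u$ if $Y\cdot V>0$, and $b=D$ otherwise. When $bu^2$ is large, the whole excursion was a weak fly-by.

\begin{lemma}\label{l:weak}
Suppose $x(t_+)$ is split, with $bu^2\ge M$. Then, with $b,u,v$ evaluated at $t_+$,
\[
\Psi(t_-)\ge v^2/2\qquad\text{and}\qquad\Psi(t_+)-\Psi(t_-)\lesssim(bu)^{-2}.
\]
\end{lemma}

The proof is in Appendix~\ref{s:app}.

Call a split point \emph{escaping} if $Y\cdot V\ge0$ and $Du^2\ge M$. Define a cost $\kappa$ as follows. It is $0$ off $\cL$ and $1$ at tight points. At split points $\kappa=\kappa_0+\kappa_1+v^{-3}$, where
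\[
\kappa_0=\frac1{v^2(D+D^2u^2)},\qquad
\kappa_1=\frac{\min(u^2,j^{-2})}{v^2}\,\mathbf 1_{\{\text{escaping}\}} .
\]
Let $\chi(y)=\min(1,\max(\frac14,y/\lambda^2))$ and $\Phi=\chi(\Psi)$. Then $\Phi(0)=\frac14$ and $\Phi(\sigma_n)=1$.

\begin{proposition}\label{p:exc}
Every excursion satisfies
\[
\Phi(t_+)-\Phi(t_-)\lesssim(t_+-t_-)/\lambda+\kappa(x(t_-))+\kappa(x(t_+)).
\]
\end{proposition}

\begin{proof}
We may assume that neither endpoint is tight and that $\Psi(t_+)>\lambda^2/4$. Then $x(t_+)$ is split.

Suppose first that $bu^2\ge M$ at $t_+$. Since $\Psi(t_-)\le\lambda^2$, Lemma~\ref{l:weak} gives $v\asymp\lambda$ and bounds the increment by $O(v^{-2}(bu)^{-2})$. This is $O(\kappa_0)$ if $b=D$, and $O(\kappa_1)$ otherwise.

Now suppose $bu^2<M$ at $t_+$. We pass through $\chi(W)$, which changes by $O((t_+-t_-)/\lambda)$ by \eqref{Kext}.

At $t_-$, if $\Psi<\lambda^2/16$, then $W\le3\Psi+O(1/\lambda)<\lambda^2/4$, so $\chi(W)=\Phi$. Otherwise $x(t_-)$ is split and $v\asymp\lambda$. The quantity $P-\frac12\mu u^2$ is at most $O(1/D)$, and it is positive only if $Du^2\lesssim1$. So \eqref{jump} gives $\chi(W)-\Phi\lesssim\kappa_0+v^{-3}$.

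At $t_+$, \eqref{jump} gives $v^2\lesssim\lambda^2+u^2$, and then
\[
\Phi-\chi(W)\lesssim\min(1,u^2\lambda^{-2}+\lambda^{-3})\lesssim u^2v^{-2}+v^{-3}.
\]
If $Du^2<M$, then $u^2v^{-2}\lesssim\kappa_0$. If $Du^2\ge M$, then $b<D$. The point is therefore escaping with $ju<M$, and $u^2v^{-2}\lesssim\kappa_1$.
\end{proof}

\subsection{Escaping States Must Be Aimed}
At a split point consider the complete graph on the four points $c_{12},q_3,q_4,q_5$. For an edge $e$ let $X_e$ and $V_e$ be the relative position and velocity of its ends. Let $V_e^\parallel$ and $V_e^\perp$ be the components of $V_e$ along and across $X_e$. The edge joining $c_{12}$ to $q_3$ is called $0$, so that $X_0=Y$ and $V_0=V$. We have $|X_e|\lesssim L$ and $|V_e|\lesssim v$ for all $e$. For $e\ne0$ we have $|X_e|\gtrsim d\gg D$.

\begin{definition}
An escaping point is \emph{aimed} if one of the following holds for some distinct edges $e,f\ne0$:
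\begin{align}
Du\,|V_e^\perp|&\le M,\tag{A1}\\
|X_e|\,|V_e^\perp|\,|V_e|&\le M\log v,\tag{A2}\\
|X_e|\,|V_e^\perp|\,|V_f^\perp|&\le M.\tag{A3}
\end{align}
\end{definition}

Condition (A2) allows a direct close encounter along $e$. Conditions (A1) and (A3) allow the attraction along one edge to steer another edge into such an encounter.

\begin{lemma}\label{l:aim}
Every escaping point on a forward orbit from $\cN$ is aimed.
\end{lemma}

The proof is in Appendix~\ref{s:app}.

\section{Proof of Theorem~\ref{t:two}(b)}\label{s:proof}

For $g\ge0$, write $\langle g\rangle$ for the left side of \eqref{occ}. We may bound it either by \eqref{occ} or by $|\cN|\sup g$. Along an orbit $\vartheta$ is locally Lipschitz, so the area formula gives, for $f\ge0$,
\begin{equation}\label{area}
\int_1^2\sum_{t:\,\vartheta(t)=\alpha}f(t)\,d\alpha=\int f(t)\,|\dot\vartheta|\,\mathbf 1_{\{1\le\vartheta\le2\}}\,dt .
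\end{equation}
In particular, for almost every $\alpha$ there are finitely many excursions before $\sigma_n$.

Let $G=\lambda^{-2}\max_{C\text{ active}}|\dot h_C|$ on the set $\{\vartheta\ge1,\ \lambda^2/4\le\Psi\le\lambda^2,\ R\le L\}$, and let $G=0$ elsewhere. On $\{\eps_n\le\eps\}$, Proposition~\ref{p:exc} gives
\[
\tfrac34=\Phi(\sigma_n)-\Phi(0)\lesssim\frac1\lambda+\int_0^TG\,dt+\sum_{t:\,\vartheta(t)=\alpha}\kappa(x(t)).
\]
Integrating over $(x,\alpha)$ and using \eqref{area} and \eqref{beta}, we obtain
\begin{equation}\label{master}
|\{\eps_n\le\eps\}|\lesssim\lambda^{-1}+\langle\kappa\beta\rangle+\langle G\rangle .
\end{equation}
We estimate the boundary flux $\langle\kappa\beta\rangle$ first, and then the bulk term $\langle G\rangle$.

\subsection{The Subcritical Boundary Fluxes}
Divide $\cL$ into dyadic shells in $v\ge\lambda/4$ and in $s$. For $s\lesssim1$, \eqref{out}, the bound on $K_\ext$ and (V3) show that the outer triangle contributes $O(\ell(s)^2\lambda^4)$. This is $O(\lambda^{8/3})$ when $s\lesssim\lambda^{-3/2}$.

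\subsubsection*{Tight points}
By (V1) and (V2), the triple contributes $O(s^3)$, while $\beta\lesssim s^{-3/2}$. Summing over $s\lesssim v^{-2}$ gives $O(v^{-3}\lambda^{8/3})$.

\subsubsection*{The terms $\kappa_0$ and $v^{-3}$}
At split points the binary contributes $O(v^{-4})$ by (V1). If $D\ge1$, then $\kappa_0\beta\lesssim1/\lambda$. On a shell with $D\le1$, the integral of $\kappa_0\beta$ over $(Y,V)$ is $O((vD)^{-1}\log v)$. These shells contribute
\[
\lesssim v^{-5}\lambda^4\log v\sum_{v^{-2}\lesssim D\le1}\frac{\ell(D)^2}{D}
\lesssim v^{-5}\lambda^4\big(\lambda^{2/3}+\lambda^{-4/3}v^2\big)\log v\lesssim v^{-3}\lambda^{8/3}\log v .
\]
For the term $v^{-3}$, note that $v^{-3}\lesssim\kappa_0$ if $D\le v^{-1/2}$, and $v^{-3}\beta\lesssim1/\lambda$ otherwise.

\subsubsection*{The term $\kappa_1$ with $D\le\lambda^{-3/2}$}
Put $w=\min(u^2,j^{-2})$. For fixed $Y$ and $u$, the integral of $w$ over the direction of $V$ is $O(1/D)$. Hence
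\begin{equation}\label{wint}
\int_{u\lesssim v}w\,dV\lesssim\frac{v^2}D,\qquad\int_{u\lesssim v}\frac wu\,dV\lesssim\frac vD .
\end{equation}
So the integral of $\kappa_1\beta$ over $(Y,V)$ is $O(v)$ on each shell. There are $O(\log v)$ shells in $D$, which again gives $O(v^{-3}\lambda^{8/3}\log v)$.

\medskip
After summing over $v$, the terms treated so far contribute $O(n\lambda^{-1/3})$ to $\langle\kappa\beta\rangle$.

\subsection{The Critical Boundary Flux}
There remains $\kappa_1$ with $D>\lambda^{-3/2}$. By Lemma~\ref{l:aim} we need only integrate over aimed points. Since $d\lesssim\lambda$ and $\vartheta\asymp1$, we have
\begin{equation}\label{Dd}
D\asymp d^{3/2}\lambda^{-1/2}.
\end{equation}
Fix dyadic shells in $v$ and in $d\lesssim L$. By (V1), their contribution is
\begin{equation}\label{Q}
\lesssim\frac{Q}{v^5D},\qquad Q=\int w\,\mathbf 1_{\{\text{aimed}\}}\mathbf 1_{\{|J'|\lesssim1\}},
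\end{equation}
where the integral is over the positions and velocities of the four points.

The edges of any spanning tree give linear coordinates for these four points. In such coordinates
\[
J'=\sum_fZ_f\times V_f,\qquad Z_f=\sum_e\mu_{ef}X_e,
\]
and every constant $\mu_{ef}$ is nonzero. To see this, write $J'$ as a mass-weighted sum over pairs of points. Then $|\mu_{ef}|=m'm''/\sum m_i$, where $m'$ and $m''$ are the masses of the two end components left when $e$ and $f$ are deleted from the tree.

Each edge $e\ne0$ lies over a side of the outer triangle, in the sense that $X_e$ equals that side up to $O(D)$. Two such edges either lie over the same side or form a spanning tree together with the edge $0$.

In the first three cases below, given $e$, we complete $\{0,e\}$ to a tree $\{0,e,g\}$ in which $e$ or $g$ lies over the shortest side. Thus $\min(|X_e|,|X_g|)\lesssim d$. We integrate first over $V_g$, which gives $O(v/|Z_g|)$ by the constraint on $J'$. The integral of $|X|^{-1}$ over any disc of radius $r$ is $O(r)$. Hence, uniformly in $Y$,
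\begin{equation}\label{pos}
\iint\frac{dX_g\,dX_e}{|Z_g|}\lesssim d^2L,\qquad\iint\frac{dX_g\,dX_e}{|X_e||Z_g|}\lesssim dL .
\end{equation}
For the first bound integrate the long edge first, and for the second integrate $X_g$ first. We also use the elementary bound
\begin{equation}\label{hyp}
\big|\{(y,z)\in\R^2:\ |y|,|z|\lesssim v,\ |yz|\le a\}\big|\lesssim a\log v\qquad\text{for }a\gtrsim1/v .
\end{equation}

\subsubsection*{Condition (A1)}
The velocity $V_e$ lies in a set of area $O(v/(Du))$. By \eqref{wint}, the velocities contribute $O(v^3D^{-2}|Z_g|^{-1})$ in all. The vector $Y$ contributes $O(D^2)$. So \eqref{pos} gives $Q\lesssim v^3d^2L$.

\subsubsection*{Condition (A2)}
By \eqref{hyp}, $V_e$ lies in a set of area $O(|X_e|^{-1}\log^2v)$. Then \eqref{wint} and \eqref{pos} give
\begin{equation}\label{Qb}
Q\lesssim v^3\,D\,dL\log^2v .
\end{equation}

\subsubsection*{Condition (A3), with $e$ and $f$ over the same side}
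With suitable orientations, $X_f=X_e\pm Y$ and $V_f=V_e\pm V$. We use the bound $w\lesssim\min(v^2,(DV_0^\perp)^{-2})$, whose integral over $V_0^\perp$ is $O(v/D)$. The component $V_e^\parallel$ contributes $O(v)$.

With these two components fixed, the map $(V_0^\parallel,V_e^\perp)\mapsto(V_f^\perp,V_e^\perp)$ is affine. Its Jacobian is $|Y\times X_f|/(D|X_f|)\asymp|\sin\theta|$, where $\theta$ is the angle between $Y$ and $X_e$. By \eqref{hyp}, these two variables contribute
\[
\lesssim\min\Big(v^2,\frac{\log v}{|X_e||\sin\theta|}\Big).
\]
The integral of this over $\theta$ is $O(|X_e|^{-1}\log^2v)$. Integrating over $X_g$, then $Y$, then $X_e$, as in the second part of \eqref{pos}, gives \eqref{Qb}.

\subsubsection*{Condition (A3), with $\{0,e,f\}$ a tree}
We may assume $|X_e|\le|X_f|$, since otherwise (A3) also holds with $e$ and $f$ exchanged. Put $Z=\mu_{0e}Y+\mu_{fe}X_f$. For large $M_0$ we have $|Z|\asymp|X_f|$. The coefficient of $V_e^\parallel$ in $J'$ has absolute value $|Z||\sin\theta|$, where $\theta$ is now the angle between $Z$ and $X_e$.

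We integrate over $V_e^\parallel$, then $V_f^\parallel$, then $(V_e^\perp,V_f^\perp)$, and then $V$. By \eqref{hyp} and \eqref{wint}, the result is
\[
\lesssim\min\Big(v,\frac1{|X_f||\sin\theta|}\Big)\cdot v\cdot\frac{\log v}{|X_e|}\cdot\frac{v^2}D .
\]
Some side of the outer triangle has length $O(d)$. Therefore $|X_e|$ lies within $O(d)$ of either $0$ or $|X_f|$. In polar coordinates, the integral over $X_e$ is then $O(v^3D^{-1}d\,|X_f|^{-1}\log^2v)$. Integrating over $X_f$ and $Y$ gives \eqref{Qb} once more.

\medskip
Insert these four bounds in \eqref{Q} and use \eqref{Dd}. The critical flux is at most a constant times
\[
\sum_{v\gtrsim\lambda}\ \sum_{d\lesssim L}v^{-2}\big(dL\log^2v+(d\lambda)^{1/2}L\big)\lesssim\eps^2n^2+\eps^{3/2},
\]
both sums being dyadic. Altogether,
\begin{equation}\label{flux}
\langle\kappa\beta\rangle\lesssim\eps^2n^2+\eps^{3/2}+n\lambda^{-1/3}.
\end{equation}

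\subsection{The Lyapunov Property Outside the Channel}
On the support of $G$ we have $v\asymp\lambda$, and \eqref{out} applies to every triple. Let $C$ be active, and let $\delta$ be its distance from the other bodies. There are three cases.

If $|C|=2$ and $\delta\ge1$, then $\lambda^{-2}|\dot h_C|\lesssim\lambda^{-3}$ by Lemma~\ref{l:basic}(c).

Next suppose $|C|=2$ and $\delta\asymp\rho$ for a dyadic $\rho\in[\lambda^{-2},1]$. Then $r_1\lesssim\lambda^{-2}$, $r_2\lesssim\rho$ and $r_3\lesssim\ell(\rho)$. By (V1)--(V3), these states have volume $O(\lambda^2\rho^2\ell(\rho)^2)$. On them $\lambda^{-2}|\dot h_C|\lesssim(\lambda\rho)^{-3}$. They contribute
\[
\lesssim\sum_\rho\frac{\ell(\rho)^2}{\lambda\rho}\lesssim\sum_\rho\big(\lambda^{-1/3}\rho^{1/3}+\lambda^{-7/3}\rho^{-1}\big)\lesssim\lambda^{-1/3}.
\]

In the remaining case some triple has diameter $O(\lambda^{-2})$. So $r_2\lesssim\lambda^{-2}$ and $r_3\lesssim\lambda^{-2/3}$. A dyadic shell in $(r_1,r_2)$ has volume $O(r_1^2r_2\lambda^{8/3})$. By Lemma~\ref{l:basic}(d), these states contribute
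\[
\lesssim\lambda^{2/3}\sum_{r_1\le r_2\lesssim\lambda^{-2}}r_1^{3/2}r_2^{-1}\lesssim\lambda^{-1/3}.
\]

Thus $\langle G\rangle\lesssim\lambda^{-1/3}$. Together with \eqref{master} and \eqref{flux}, this proves Theorem~\ref{t:two}(b), and with it Theorem~\ref{t:main}.\qed

\section{Proof of Theorem~\ref{t:allN}}\label{s:allN}

Now $N$ and the dimension are arbitrary, and we use canonical coordinates $(q,p)$ on the full phase space. We need the energy--capacity inequality \cite[Chapter~5]{HZ}: if the time-$t$ map of a compactly supported Hamiltonian $F$ on a standard symplectic vector space moves a symplectically embedded closed ball of radius $a$ off itself, then $t(\max F-\min F)\ge\pi a^2$.

Suppose a closed ball $\mathcal B$ of radius $a$ consists of data leading to non-collision singularities. The function $T$ is lower semicontinuous. By Baire's theorem we may shrink $\mathcal B$ so that $T\le T_0$ on it. In this section constants may depend on $\mathcal B$ and $T_0$.

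\subsubsection*{Squeezing the ball}
Let $\Lambda$ be large. Consider
\[
H_\gamma=H+\gamma\sum_{i<k}m_im_kr_{ik}^{-2},\qquad0<\gamma\le1 .
\]
Its potential is bounded below and tends to $+\infty$ at collisions, so its flow is complete. By continuous dependence and compactness, we can choose $\gamma$ so small that every $H_\gamma$-orbit from $\mathcal B$ has $I>\Lambda$ at some time before $T_0$.

Along these orbits $\ddot I=2U+4H_\gamma$. So $I+C_1t^2$ is convex, for a constant $C_1$ independent of $\gamma$ and $\Lambda$. It follows that $\dot I\gtrsim I\gtrsim\Lambda$ at time $T_0$. Since $\dot I^2\le8IK$ and $K\le U+H_\gamma$, the image $\mathcal B'$ of $\mathcal B$ at time $T_0$ satisfies
\[
\mathcal B'\subset\{U\ge c\Lambda,\ K\le2U\}
\]
for a constant $c>0$. The set $\mathcal B'$ is compact and free of collisions.

\subsubsection*{Displacing the image}
We first check that $|\nabla U|\gtrsim U^2$. Start with $C$ equal to the closest pair. Keep adding any body whose distance from $C$ is at most $\Gamma\operatorname{diam}C$, where $\Gamma$ is a large constant. The final set has diameter $O(1/U)$, and
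\[
\sum_{i\in C}(q_i-c_C)\cdot\nabla_iU=-U_C\big(1+O(\Gamma^{-2})\big).
\]
Since $U_C\asymp U$, the bound follows.

Now let
\[
F=-U^{3/2}\,\frac{p\cdot\nabla U}{|\nabla U|^2}.
\]
Along its flow, $U^{-1/2}$ increases at rate $\frac12$ and $|\dot q|\lesssim U^{-1/2}$. The equation for $p$ is linear, so the flow exists for all positive times. It moves $\mathcal B'$ off itself in time $2(c\Lambda)^{-1/2}$.

On $\mathcal B'$ we have $|F|\lesssim1$. Since $F$ is conserved, the same bound holds on the compact set swept out by $\mathcal B'$ in that time. Cut $F$ off outside a small neighborhood of this set. The energy--capacity inequality gives $a^2\lesssim\Lambda^{-1/2}$, which is false for large $\Lambda$.\qed

\section{Conclusion}

We have used a piecewise construction, resembling that of \cite{HM}, for a Hamiltonian flow, with volume estimates in place of sign conditions on the fluxes. The proof uses nothing about a strong triple encounter except approximate conservation of its energy. For this reason it applies to all masses, and to long or chaotic encounters.

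The count \eqref{count} also shows where the argument stops. For six planar bodies a single aimed flight no longer has small flux. It seems that one would have to combine the aiming conditions on both sides of a triple encounter, which requires real information about three-body scattering. We leave the measure question for $N\ge6$ open, along with the density of global solutions.

\appendix
\section{}\label{s:app}

In both proofs the implicit constants do not depend on $M$, which is taken large.

\begin{proof}[Proof of Lemma~\ref{l:weak}]
The symbols $V,D,b,u,v$ denote values at $t_+$, while $Y$ varies with time. Since $u\lesssim v$, we have $b\gtrsim Mv^{-2}$. Let $[t',t_+]$ be the largest subinterval of $[t_-,t_+]$ ending at $t_+$ on which
\begin{equation}\label{boot}
h_{12}\le-v^2/2,\qquad|\dot Y-V|\le u/4,\qquad|Y|\ge b/4 .
\end{equation}
On this interval $|\xi|\lesssim v^{-2}\lesssim|Y|/M$. Hence $s\asymp|Y|$, and the other bodies are at distance $\gtrsim|Y|$ from the pair. By \eqref{in} and Lemma~\ref{l:basic}(c),
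\[
|\ddot Y|\lesssim|Y|^{-2},\qquad|\dot h_{12}|\lesssim v^{-1}|Y|^{-3},\qquad
|Y\times\ddot Y|\lesssim\frac{|\xi|}{|Y|^2}+\frac{s^2}{d^3}\lesssim\frac1{v^2|Y|^2}+\frac1\lambda .
\]

The component of $Y$ along $V$ increases at rate at least $u/2$. Therefore $\int|Y|^{-k}dt\lesssim u^{-1}b^{1-k}$ for $k=2,3$. Since $|Y|\lesssim R\le\lambda$, we also have $t_+-t'\lesssim\lambda/u$. The changes over the interval thus satisfy
\[
|\Delta\dot Y|\lesssim\frac1{ub}\le\frac uM,\qquad
|\Delta h_{12}|\lesssim\frac1{(ub)^2}\lesssim\frac{v^2}{M^2},\qquad
|\Delta(Y\times\dot Y)|\lesssim\frac1u\le\frac{ub}M .
\]
The first two bounds improve the first two conditions in \eqref{boot}.

If $Y(t_+)\cdot V>0$, then $|Y\times\dot Y|=ub$ at $t_+$, and the third bound gives $|Y|\ge b/2$. Otherwise $b=D$, and
\[
|Y(t_+-t)|\ge(D^2+t^2u^2)^{1/2}-tu/4\ge3b/4 .
\]
All of \eqref{boot} is strictly improved, so $t'=t_-$. The lemma follows from $\Psi(t_-)\ge-h_{12}(t_-)$.
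\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:aim}]
Suppose an escaping point is not aimed. Restart time there, so that $I\to\infty$ by time $1$. The symbols $D,u,v,X_e,V_e$ denote initial values. Let $X_e(t)=X_e+tV_e$ be the free motion, and put
\[
a_e=\int_0^\infty\frac{dt}{|X_e(t)|^2},\qquad E_e(t)=\int_0^t\frac{t-t'}{|X_e(t')|^2}\,dt'\le ta_e .
\]
For $e\ne0$ put $j_e=|X_e||V_e^\perp|$. For $t\ge0$ we have
\begin{align*}
a_0&\lesssim\frac1{Du},&|X_0(t)|&\ge\max(D,tu),\\
a_e&\le\frac\pi{j_e},&|X_e(t)|&\ge\max\Big(\frac{j_e}{|V_e|},\,t|V_e^\perp|\Big)\qquad(e\ne0).
\end{align*}
Since $Du^2\ge M$ and (A2) fails, every edge satisfies
\begin{equation}\label{far}
|X_e(t)|\gtrsim Mv^{-2},\qquad a_e\lesssim v/M .
\end{equation}

We claim that
\begin{equation}\label{dev}
E_e(t)\lesssim|X_f(t)|/M\qquad\text{for all edges }e,f\text{ and }0\le t\le1 .
\end{equation}
For $e=f=0$ this follows from $Du^2\ge M$. If exactly one of $e,f$ is $0$, it follows from the failure of (A1), since $D$ is the smallest edge length. If $e$ and $f$ are distinct and nonzero, it follows from the failure of (A3).

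Finally let $e=f\ne0$. The failure of (A2) says that $j_e|V_e|>M\log v$, and in particular $|V_e|^2/j_e\lesssim v^3$. Using $(t-t')|V_e|\le|X_e(t)|+|X_e(t')|$, we find
\[
E_e(t)\le\frac{a_e|X_e(t)|}{|V_e|}+\frac1{|V_e|}\int_0^1\frac{dt'}{|X_e(t')|}
\lesssim\frac{|X_e(t)|}{j_e|V_e|}+\frac{\log v}{|V_e|^2}\lesssim\frac{|X_e(t)|}M .
\]
This proves \eqref{dev}.

Now follow the true motion for as long as $h_{12}\le-v^2/2$ and each relative position is within $|X_f(t)|/2$ of $X_f(t)$. By \eqref{far} and Lemma~\ref{l:basic}(c), the binary is much smaller than every edge during this time. So each of the four points has acceleration $O(\sum_e|X_e(t)|^{-2})$. By \eqref{dev}, each relative position is then within $O(|X_f(t)|/M)$ of $X_f(t)$. Moreover,
\[
|\Delta h_{12}|\lesssim v^{-1}\sum_e\int_0^1|X_e(t)|^{-3}dt\lesssim v^2/M^2
\]
by \eqref{far}. Both conditions are strictly improved, so they hold until the singular time. The positions therefore stay bounded, which contradicts $I\to\infty$.
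\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} A.~Athreya, T.~Kolba and J.~C.~Mattingly, Propagating Lyapunov functions to prove noise-induced stabilization, \emph{Electron. J. Probab.} 17 (2012), no.~96.

\bibitem{Fl} S.~Fleischer, \emph{Improbability results on collision and non-collision orbits in multibody systems via the Poincar\'e surface method}, doctoral thesis, Universit\"at Erlangen-N\"urnberg.

\bibitem{FK} S.~Fleischer and A.~Knauf, Improbability of collisions in $n$-body systems, \emph{Arch. Ration. Mech. Anal.} 234 (2019); arXiv:1802.08564.

\bibitem{FKw} S.~Fleischer and A.~Knauf, Improbability of wandering orbits passing through a sequence of Poincar\'e surfaces of decreasing size, \emph{Arch. Ration. Mech. Anal.} 231 (2019); arXiv:1802.08566.

\bibitem{Ger84} J.~L.~Gerver, A possible model for a singularity without collisions in the five body problem, \emph{J. Differential Equations} 52 (1984), 76--90.

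\bibitem{Ger91} J.~L.~Gerver, The existence of pseudocollisions in the plane, \emph{J. Differential Equations} 89 (1991), 1--68.

\bibitem{Graf} G.~M.~Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm. Math. Phys.} 132 (1990), 73--101.

\bibitem{HM} D.~P.~Herzog and J.~C.~Mattingly, Noise-induced stabilization of planar flows I, \emph{Electron. J. Probab.} 20 (2015); arXiv:1404.0957.

\bibitem{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic Invariants and Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem{Kn} A.~Knauf, Asymptotic velocity for four celestial bodies, \emph{Philos. Trans. Roy. Soc. A} 376 (2018); arXiv:1811.08266.

\bibitem{McG} R.~McGehee, Von Zeipel's theorem on singularities in celestial mechanics, \emph{Exposition. Math.} 4 (1986), 335--345.

\bibitem{Qu} M.~Quaschner, A general improbability result for non-collision singularities as subsystems with at most four particles, arXiv:2609.00876 (2026).

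\bibitem{Saari71} D.~G.~Saari, Improbability of collisions in Newtonian gravitational systems, I and II, \emph{Trans. Amer. Math. Soc.} 162 (1971), 267--271, and 181 (1973), 351--368.

\bibitem{Saari77} D.~G.~Saari, A global existence theorem for the four-body problem of Newtonian mechanics, \emph{J. Differential Equations} 26 (1977), 80--111.

\bibitem{Simon} B.~Simon, Fifteen problems in mathematical physics, in \emph{Perspectives in Mathematics}, Birkh\"auser, 1984, 423--454.

\bibitem{Xia} Z.~Xia, The existence of noncollision singularities in Newtonian systems, \emph{Ann. of Math.} 135 (1992), 411--468.

\bibitem{Xue} J.~Xue, Non-collision singularities in a planar 4-body problem, \emph{Acta Math.} 224 (2020), 253--388.

\end{thebibliography}

\end{document}
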